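\documentclass[letterpaper,11pt]{article}

\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red,urlcolor=blue]{hyperref}

\setlist[enumerate]{label=(\arabic*),leftmargin=*}
\setlist[itemize]{leftmargin=*}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\TV}{TV}
\def\eps{\varepsilon}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\tO{\widetilde{O}}
\def\mA{\mathbf{A}}
\def\sP{\mathcal{P}}
\def\sD{\mathcal{D}}
\def\ee{\mathrm{e}}

\title{An Equivalence between Dynamic Graph Streaming\\ and Incidence Sketching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that every one-pass dynamic semi-streaming algorithm for a componentwise graph problem can be replaced by an \emph{incidence sketch}, in which each vertex takes an expected polylogarithmic number of linear measurements of its own edges.
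Componentwise problems include spanning forests, connectivity certificates, cut and spectral sparsifiers, and spanners.
The algorithm only has to be correct on streams in which the graph is simple at all times.
Earlier simulations of randomized streaming algorithms by linear sketches pass through multigraphs, which Kallaugher and Price (STOC 2020) showed to be unavoidable for general streaming problems, and they produce measurements that are not local.
More generally, we prove that for \emph{every} graph problem the incidence sketching dimension equals an amortized streaming space complexity, up to polylogarithmic factors and an additive $\tO(n)$.
For weighted graphs in turnstile streams, we obtain the equivalence for all space bounds above $n$, with no loss in the exponent.

Our proof hides the input among many decoy streams.
The decoys prevent the algorithm from noticing the order of the input's updates, so it remains correct even when these updates are illegal.
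This lets us extract a linear sketch by Fourier analysis.
We then attach a random anchor graph, following an idea of Chen, Chen, and Yang (2026), and use it to split each edge's contribution to the sketch between its two endpoints.
\end{abstract}

\section{Introduction} \label{sec:intro}

A dynamic graph stream presents an $n$-vertex graph as a sequence of edge insertions and deletions.
An algorithm reads the sequence once and then answers a question about the final graph.
The central regime is \emph{semi-streaming}, where the algorithm has $\tO(n)$ bits of memory.
Ahn, Guha, and McGregor~\cite{AGM12a} showed that this suffices to find a spanning forest.
Similar algorithms are now known for cut sparsifiers~\cite{AGM12b}, spectral sparsifiers~\cite{KLMMS17}, spanners of large stretch~\cite{FKN21}, vertex connectivity~\cite{AS23}, and approximate minimum cut~\cite{LNSW26}.

These algorithms share one design.
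Identify a graph with its vector $x \in \Z^{\binom{n}{2}}$ of edge multiplicities, and let $x_v \in \Z^{n-1}$ be the restriction of $x$ to the pairs containing $v$.
A \emph{linear sketch} stores $\mA x$ for a random matrix $\mA$ chosen independently of $x$, and its \emph{dimension} is the number of rows of $\mA$.
An \emph{incidence sketch}~\cite{CKL22} is a linear sketch of the special form
\begin{align*}
	(\mA_1 x_1, \mA_2 x_2, \dots, \mA_n x_n).
\end{align*}
An incidence sketch does more than a streaming algorithm is asked to do.
It can be merged across machines, it is indifferent to the order of the updates, and an update touches only two vertices.
It is also a protocol for \emph{distributed sketching}, where each vertex sees its own edges and sends a single message to a referee.

The design makes two commitments, linearity and locality, and it has been unclear whether either one costs anything.
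This matters for lower bounds, since several of them were proved only for distributed sketching~\cite{AKO20,Yu21}, for incidence sketches~\cite{CKL22}, or for a subclass of incidence sketches~\cite{AKY23}.

Regarding linearity, Li, Nguyen, and Woodruff~\cite{LNW14} and Ai, Hu, Li, and Woodruff~\cite{AHLW16} simulated turnstile algorithms by linear sketches, assuming correctness on extremely long streams.
Jiang, Liu, and Yu~\cite{JLY26}, extending an approach of Hosseini, Lovett, and Yaroslavtsev~\cite{HLY19}, reduced the length to a polynomial.
The streams in these simulations pass through large multiplicities.
They therefore say nothing about an algorithm for \emph{simple streams}, in which only absent edges are inserted and only present edges are deleted.
Kallaugher and Price~\cite{KP20} singled out graph streams as the setting where an equivalence would be most useful, and they showed that a fully general one is impossible.
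When the vector stays binary throughout the stream, a nonlinear algorithm can be exponentially more efficient than every linear sketch.
Lower bounds for simple streams have consequently needed arguments of their own, as in the work of Dark and Konrad~\cite{DK20} on matchings.

Locality also fails in general.
As Filtser, Kapralov, and Nouri~\cite{FKN21} observed, a graph with only $\sqrt{n}$ non-isolated vertices can be recovered from $\tO(n)$ linear measurements, while a distributed sketch needs about $\sqrt{n}$ bits from a typical vertex.
On the positive side, Chen, Chen, and Yang~\cite{CCY26} recently proved an $\Omega(n^{6/5})$ bound on the sketching dimension of weighted spectral sparsification by reducing arbitrary real linear sketches to incidence sketches on their hard instances.
Their reduction uses exact linear algebra and very heavy edges, and it starts from a sketch that is already linear.

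This leaves the basic question open.
For the problems that graph streaming actually studies, can a general algorithm do better than an incidence sketch?

\subsection{Our Results}

We show that in the semi-streaming regime it cannot, for a broad class of problems.

A \emph{graph problem} $\sP$ assigns a set of valid answers to each graph.
Let $G$ be a graph on $[n]$ and let $\iota$ be an injection from $[n]$ into the vertex set of a graph $G'$.
We say that $G'$ \emph{hosts $G$ at $\iota$} if $G'$ is the disjoint union of the copy $\iota(G)$ and an arbitrary graph on the other vertices.
We call $\sP$ \emph{componentwise} if a valid answer for $G$ can always be computed from $\iota$ and any valid answer for $G'$.
Examples are spanning forests, $k$-connectivity certificates, $(1 \pm \eps)$-cut and spectral sparsifiers, spanners and distance estimates of a given stretch, effective resistances, and maximal independent sets.
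In each case one restricts the answer to $\iota([n])$.
A problem with a global objective, such as approximate maximum matching, need not be componentwise.

\begin{theorem} \label{thm:main}
	There is an absolute constant $c$ with the following property.
	Let $\sP$ be a componentwise problem that has a one-pass algorithm for simple streams with error $\delta$ and $n \cdot s(n)$ bits of space, where $s(n) \ge 1$.
	Then $\sP$ has an incidence sketch with error $\delta + 1/n$ and integer entries in $[0,n^c]$, in which each vertex takes $O\bigl(s(n^c) \log^3 n\bigr)$ measurements in expectation.
\end{theorem}

If $s(n)$ is polylogarithmic, or $n^{o(1)}$, then so is $s(n^c)$.
Any dependence of $s$ on other parameters, such as $k$ or $1/\eps$, is preserved.
Conversely, an incidence sketch can be maintained under arbitrary updates by storing each measurement modulo $n^{c+1}$.
Hence, for componentwise problems, the following are equivalent up to $o(1)$ in the error:
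\begin{enumerate}
	\item an $\tO(n)$-bit algorithm for simple streams;
	\item an $\tO(n)$-bit algorithm for all turnstile streams that end in a simple graph;
	\item an incidence sketch of dimension $\tO(n)$ with polynomially bounded integer entries.
\end{enumerate}
In particular, every such semi-streaming algorithm yields a one-round distributed protocol with messages of polylogarithmic expected length.
In the other direction, a lower bound of $n^{\gamma}$ on the expected average message length in distributed sketching implies a space lower bound of $n^{1+\Omega(\gamma)}$ for simple streams.

Theorem~\ref{thm:main} follows from a characterization that makes no assumption on the problem.
A \emph{$p$-fold host} is a host on the vertex set $[n] \times [p]$ with $\iota(v) \in \{v\} \times [p]$ for all $v$.
An algorithm or sketch \emph{solves $\sP$ inside $p$-fold hosts} if it processes such a host, receives $\iota$ only afterwards, and outputs a valid answer for the hosted graph.
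The error bound is required for each fixed input and $\iota$.
A $p$-fold host has room for $p$ disjoint instances, so the space divided by $p$ is an amortized cost per instance.

\begin{theorem} \label{thm:amortized}
	There is an absolute constant $c$ such that the following holds for every graph problem $\sP$, every $n \ge 2$, and every $p \ge n^c$.
	\begin{enumerate}
		\item If an $S$-bit algorithm for simple streams solves $\sP$ inside $p$-fold hosts with error $\delta$, then $\sP$ has an incidence sketch with error $\delta + 1/n$, integer entries in $[0,n^c]$, and expected dimension $O\bigl((S/p + n) \log^3 n\bigr)$.
		\item If $\sP$ has an incidence sketch with error $\delta$, integer entries in $[0,n^c]$, and dimension $D$, then an algorithm with $S/p = O(D \log n)$ solves $\sP$ inside $p$-fold hosts with error $\delta$.
	\end{enumerate}
\end{theorem}

Theorem~\ref{thm:amortized} also covers connectivity testing and the global minimum cut value, which are not componentwise.
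After receiving $\iota$, add $n$ new vertices and join them to each other, to $\iota(1)$, and to all vertices outside $\iota([n])$.
The added edges form an $n$-edge-connected graph that meets $\iota(G)$ in one vertex, so the resulting graph has the same minimum cut value as $G$.

\paragraph{Weighted graphs.}
The polynomial padding in Theorem~\ref{thm:main} turns space $n^{1+\gamma}$ into dimension $n^{1+O(\gamma)}$.
For graphs with nonnegative integer weights, it suffices to double the number of vertices.
A \emph{strict turnstile stream} changes one weight by $\pm 1$ at a time and keeps all weights nonnegative.

\begin{theorem} \label{thm:weighted}
	There is an absolute constant $c$ with the following property.
	Let $\sP$ be a componentwise problem on weighted graphs.
	Suppose an $S$-bit algorithm solves $\sP$ with error $\delta$ on all $2n$-vertex strict turnstile streams of length at most $(nW)^c$.
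	Then, on $n$-vertex graphs with weights in $\{0,\dots,W\}$, $\sP$ has an incidence sketch with error $\delta + 1/n$, integer entries in $[0,(nW)^c]$, and expected dimension $O\bigl((S+n) \log^3 (nW)\bigr)$.
\end{theorem}

Thus, for polynomially bounded integer weights, the restriction to incidence sketches in~\cite{CKL22} loses only polylogarithmic factors against all turnstile algorithms.
This holds for each of the three problems studied there: cut sparsifiers, spectral sparsifiers, and spanners.

\paragraph{Scope.}
As in~\cite{LNW14,AHLW16,JLY26}, our sketches are non-uniform, and we make no claim about the time needed to construct or decode them.
Our bounds on the number of measurements at a vertex hold in expectation; Markov's inequality gives a worst-case bound on the total.
We treat only one-pass algorithms, and we do not know whether the polynomial padding is necessary for simple graphs.

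\section{Technical Overview} \label{sec:overview}

The proof has two stages.
The first makes the algorithm linear, and the second makes the linear sketch local.
Both use the same extraction step.

\paragraph{Extracting measurements.}
We start from the experiment of~\cite{HLY19,JLY26}.
Insert independent random vectors $X_1,\dots,X_L$, and then subtract $D = \sum_j X_j - x$ to arrive at the input $x$.
Suppose a transcript $\Pi$ reveals about $t$ bits on each $X_j$ and leaves the $X_j$ independent.
Then the conditional law of $D$ essentially depends on $x$ only through $\tO(t)$ linear measurements.
Hence any function of $(\Pi,D)$ can be sampled from a linear sketch of $x$.
For simple streams the experiment is illegal, because it inserts the same edge many times.

\paragraph{Making illegal updates harmless.}
We pack many edge-disjoint copies of the complete graph into a large host, and we run the experiment on a random one of them.
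The other copies run legal streams.
Some are \emph{decoys}, which flip a coin to choose between two short update sequences.
The algorithm has far fewer bits than there are decoys, so its state depends very little on a typical coin.
It also cannot tell which copy is the real one.
Therefore, on the real copy, we can swap two consecutive updates or cancel two opposite ones with almost no effect on the answer.
Polynomially many such moves turn the illegal experiment into a legal stream.
The algorithm is correct on that stream, so it is correct on the experiment too.

\paragraph{Keeping the transcript uninformative.}
The memory of the algorithm is large enough to store the real copy outright.
To prevent this, whenever the real copy inserts $X_j$, many \emph{masking} copies insert random graphs of their own.
Masking edges that touch the real copy must be deleted at the end, so we include them in the transcript.
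The other masking edges stay in the host and are never revealed.
By Shearer's inequality, the transcript then tells us about $X_j$ only as much as the real vertices' share of the memory.

\paragraph{Splitting an edge between its endpoints.}
We now have a linear sketch $\mA$, which we apply to the input together with a random \emph{anchor} graph on a separate vertex set $C$.
For a pair $uv$ of input vertices, a random graph on $C \cup \{u,v\}$ has almost the same sketch distribution with and without $uv$.
Coupling the two cases expresses the column of $uv$ as a contribution from $u$, a contribution from $v$, and a change in the anchor.
The sketch of the host thus becomes $\sum_v \Lambda_v x_v$ plus terms that do not depend on $x$, where each $\Lambda_v$ is linear.
The vector $\Lambda_v x_v$ may determine all of $x_v$.
Seen through the remaining randomness of the anchor, however, it carries little information, and a second use of the extraction step compresses it.

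\paragraph{Comparison with earlier proofs.}
The anchor comes from~\cite{CCY26}, as does the plan of representing an edge by two stars and a residual inside the anchor.
That paper bounds the stars by averaging leverage scores and absorbs the residual in heavy anchor weights.
We average entropies instead, which applies to discrete noise.
For simple graphs, we let the anchor depend on the input through a coupling, so that there is no residual to absorb.
The extraction step is a variant of the translation-invariance argument of~\cite{JLY26}, which uses discrete Gaussian increments and has sharper logarithmic factors.
We need binary increments and a hypothesis on mutual information, so we include a proof.
Hiding one coordinate among many is standard in information complexity~\cite{BJKS04}.
The main new step is to use it to make an algorithm work on streams outside its promise.

\paragraph{Paper organization.}
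Section~\ref{sec:prelim} fixes the models and two information inequalities.
Section~\ref{sec:extract} proves the extraction step.
Section~\ref{sec:linear} converts algorithms for simple streams into linear sketches.
Section~\ref{sec:local} converts linear sketches into incidence sketches and proves the three theorems.

\section{Preliminaries} \label{sec:prelim}

\paragraph{Basic notation.}
Entropy $H$ and mutual information $I$ are measured in bits, and $\TV$ is total variation distance.
We identify a pair of vertices with its unit vector and a set of pairs with its indicator vector.
For an injection $\iota$, we write $\iota(x)$ for the copy of the graph $x$ on the image of $\iota$.

\paragraph{Models.}
An $S$-bit streaming algorithm has a free random string $r$, a state in $\{0,1\}^S$, and a transition function determined by $r$.
Its answer is a function of $r$, the final state, and the query $\iota$ if there is one.
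We extend the transition function arbitrarily to all pairs of a state and an update, so the algorithm can be run on any stream.
Transitions that depend on time can be modeled by storing a counter, whose cost is negligible in all our bounds.

A linear sketch consists of shared randomness, an integer matrix $\mA$ determined by it, and a randomized decoder that sees the shared randomness, $\mA x$, and the query.
The number of rows may be random.

\subsection{Information Inequalities}

If $B$ is a uniform bit and $\Delta$ is the TV distance between the laws of $M$ given $B=0$ and given $B=1$, then Pinsker's inequality gives
\begin{align} \label{eqn:pinsker}
	\Delta^2 \le 2 I(B;M).
\end{align}
We also use the following standard form of Shearer's inequality.

\begin{lemma} \label{lem:shearer}
	Let $(Y_e)_{e \in F}$ be independent, and let $F_1,\dots,F_h \subseteq F$ contain each index at most $d$ times in total.
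	Then $\sum_i I(Y_{F_i};M) \le d \, H(M)$ for every discrete random variable $M$.
\end{lemma}

\begin{proof}
	Order $F$ and put $a_e \coloneqq I(Y_e; M, Y_{<e})$.
	By independence and the chain rule, $\sum_e a_e = I(Y_F;M) \le H(M)$.
	The same expansion gives $I(Y_{F_i};M) = \sum_{e \in F_i} I\bigl(Y_e; M, (Y_g)_{g \in F_i, g < e}\bigr) \le \sum_{e \in F_i} a_e$.
\end{proof}

Fix a sketch matrix $\mA$ and a finitely supported distribution $\sD$ on $\Z$.
For a set $F$ of pairs, let $Y$ have independent $\sD$-distributed entries on $F$ and zeros elsewhere, and define $f_{\sD}(F) \coloneqq H(\mA Y)$.
For $F' \subseteq F$,
\begin{align} \label{eqn:marginal}
	f_{\sD}(F) - f_{\sD}(F \setminus F') = I(Y_{F'}; \mA Y).
\end{align}
Write $F - w$ for the pairs of $F$ that avoid the vertex $w$.
Lemma~\ref{lem:shearer} then gives
\begin{align} \label{eqn:averaging}
	\sum_{e \in F} \bigl(f_{\sD}(F) - f_{\sD}(F \setminus \{e\})\bigr) \le f_{\sD}(F),
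	\qquad
	\sum_{w} \bigl(f_{\sD}(F) - f_{\sD}(F - w)\bigr) \le 2 f_{\sD}(F).
\end{align}

\section{Extracting Linear Measurements from a Transcript} \label{sec:extract}

\begin{lemma}[Extraction] \label{lem:extract}
	For integers $m,W \ge 1$ and $\eps \in (0,1)$, there is a positive integer $L = L(m,W,\eps) \le (2mW/\eps)^{O(1)}$ with the following property.
	Let $X_1,\dots,X_L$ be independent and uniform in $\{0,1\}^m$.
	Suppose they remain independent conditional on a random variable $\Pi$, and that $\frac{1}{L} \sum_j I(X_j;\Pi) \le t$.
	Then there are a matrix $\mA$ determined by $\Pi$ and a randomized decoder such that:
	\begin{enumerate}
		\item $\mA$ has integer entries in $[0,(2mW/\eps)^{O(1)}]$ and $O\bigl((t+1)\log(2mW)\bigr)$ rows in expectation;
		\item for every $x \in \{0,\dots,W\}^m$, the decoder maps $(\Pi,\mA x)$ to a vector $\widehat{D} \in \{-W,\dots,L\}^m$ with
		\begin{align*}
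			\TV\Bigl(\bigl(\Pi,\widehat{D}\bigr), \bigl(\Pi, {\textstyle\sum_j} X_j - x\bigr)\Bigr) \le \eps.
		\end{align*}
	\end{enumerate}
\end{lemma}

Let $J$ be the least positive integer with $2^J > (2JW+1)^m$, so $J = O(m \log(2mW))$.
Let $Q$ be the least power of two with $Q \ge 2JWm$.
Set $\eta \coloneqq \eps^2/100$ and $\gamma \coloneqq \eta^2/(16JQ^2)$, and let $L$ be the least positive integer with
\begin{align} \label{eqn:L}
	4 (L+1)^m \exp(-\gamma L/2) \le \eps.
\end{align}
Then $L$ is polynomial in $2mW/\eps$, and $\log Q = O(\log(2mW))$.

Write $\ee(a) \coloneqq \exp(2\pi \mathrm{i} a)$, and let $\|a\|$ be the distance from $a$ to the nearest integer.
For a measure $\mu$ on $\Z^m$ and $\zeta \in [0,1)^m$, let $\widehat{\mu}(\zeta) \coloneqq \sum_z \mu(z) \, \ee(\zeta \cdot z)$.
In the next two subsections we fix distributions $\mu_1,\dots,\mu_L$ on $\{0,1\}^m$ and define their set of \emph{heavy frequencies} as
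\begin{align*}
	\Omega \coloneqq \Bigl\{\zeta \in [0,1)^m : \frac{1}{L} \sum_{j} \bigl(1 - |\widehat{\mu}_j(\zeta)|^2\bigr) \le \gamma\Bigr\}.
\end{align*}

\subsection{Controlling the Heavy Frequencies}

\begin{lemma} \label{lem:frequencies}
	Let $t \coloneqq \frac{1}{L}\sum_j (m - H(\mu_j))$ and $q \coloneqq \lceil 2JWm/\eta \rceil$.
	There is a matrix $\mA$ with entries in $\{0,\dots,q\}$ and at most $(6t+2)\log Q + 2$ rows such that every $v \in \{-W,\dots,W\}^m$ with $\mA v = 0$ satisfies $\|\zeta \cdot v\| \le \eta$ for all $\zeta \in \Omega$.
\end{lemma}

\begin{proof}
	Greedily choose pairs $(\zeta_i,v_i) \in \Omega \times \{-W,\dots,W\}^m$ with
	\begin{align*}
		\|\zeta_i \cdot v_i\| > \eta \qquad \text{and} \qquad \|\zeta_h \cdot v_i\| \le \frac{\eta}{2J} \quad \text{for all } h < i.
	\end{align*}
	Stop when no further pair exists or when $J$ pairs have been chosen, and let $d$ be the number of pairs.
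	Define $\psi(v) \coloneqq \max_{i \le d} \|\zeta_i \cdot v\|$, with $\psi = 0$ if $d=0$.
	This function is symmetric and subadditive.

	Consider the sums of the $v_i$ over two distinct subsets of $[d]$, and let $i$ be the first index on which the subsets differ.
	Testing the difference of the sums against $\zeta_i$ shows that it has $\psi > \eta - J \cdot \eta/(2J) = \eta/2$.
	In particular, the $2^d$ subset sums are distinct points of $\{-JW,\dots,JW\}^m$, so $d < J$.
	Thus the process stopped because no further pair exists.

	Let the rows of $\mA$ be $\lfloor q\zeta_i \rfloor$, rounded entrywise.
	If $\mA v = 0$, then $|\zeta_i \cdot v| \le mW/q \le \eta/(2J)$ for all $i$.
	Since no further pair exists, $\|\zeta \cdot v\| \le \eta$ for all $\zeta \in \Omega$.

	It remains to bound $d$.
	For independent samples $X,X'$ from $\mu_j$,
	\begin{align*}
		1 - |\widehat{\mu}_j(\zeta)|^2 = \E\bigl[1 - \cos\bigl(2\pi \zeta \cdot (X-X')\bigr)\bigr] \ge 8 \E \|\zeta \cdot (X-X')\|^2.
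	\end{align*}
	Hence $\E\bigl[\psi(X-X')^2\bigr]$ is at most $J\gamma/8$ on average over $j$.
	By Markov's inequality, some $j$ satisfies both $m - H(\mu_j) \le 3t$ and $\E\bigl[\psi(X-X')^2\bigr] \le J\gamma/2$.
	For a suitable value $y$ of $X'$, the set $B \coloneqq \bigl\{z \in \{0,1\}^m : \psi(z-y) \le \sqrt{J\gamma}\bigr\}$ has $\mu_j(B) \ge 1/2$.
	From $H(\mu_j) \le 1 + \mu_j(B) \log|B| + (1-\mu_j(B)) m$ we obtain $|B| \ge 2^{m-6t-2}$.

	Now use elements of $B$ as binary digits:
	\begin{align*}
		B' \coloneqq \Bigl\{\sum_{0 \le i < \log Q} 2^i z_i : z_i \in B\Bigr\} \subseteq \{0,\dots,Q-1\}^m.
	\end{align*}
	Then $|B'| = |B|^{\log Q} \ge Q^{m-6t-2}$, and the difference of any two points of $B'$ has $\psi \le 2Q\sqrt{J\gamma} = \eta/2$.
	So the translates of $B'$ by the $2^d$ subset sums are disjoint.
	They lie in a box with $(Q+2JW)^m \le 4Q^m$ points, which gives $2^d \le 4Q^{6t+2}$.
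\end{proof}

\subsection{Invariance under Translation}

\begin{lemma} \label{lem:translation}
	Let $Z$ have law $\mu \coloneqq \mu_1 * \cdots * \mu_L$.
	If $v \in \Z^m$ satisfies $\|\zeta \cdot v\| \le \eta$ for all $\zeta \in \Omega$, then $\TV(Z,Z+v) \le \eps$.
\end{lemma}

\begin{proof}
	We argue as in the proof of Bernstein's inequality for band-limited functions.
	Let $\phi$ be the $1$-periodic function that, on $[-1/2,1/2]$, equals $a$ for $|a| \le \eta$, vanishes for $|a| \ge 2\eta$, and is linear in between.
	Expand $g(a) \coloneqq 1 - \ee(\phi(a))$ as $\sum_{h \in \Z} w_h \, \ee(ha)$.
	The function $g$ is $2\pi$-Lipschitz, bounded by $2\pi\eta$, and supported on an arc of length $4\eta$.
	Thus $|w_0| \le 8\pi\eta^2$, and Parseval's identity for $g'$ gives $\sum_h h^2 |w_h|^2 \le 4\eta$.
	By Cauchy--Schwarz,
	\begin{align*}
		\sum_h |w_h| \le 8\pi\eta^2 + \sqrt{4\eta \cdot \pi^2/3} \le 4\sqrt{\eta}.
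	\end{align*}

	Let $\nu \coloneqq \mu - \delta_v * \mu$ and $\nu' \coloneqq \sum_h w_h \, \delta_{hv} * \mu$, where $\delta_z$ is the point mass at $z$.
	Then $\|\nu'\|_1 \le 4\sqrt{\eta}$, and the Fourier transform of $\nu - \nu'$ is $\bigl(\ee(\phi(\zeta \cdot v)) - \ee(\zeta \cdot v)\bigr) \widehat{\mu}(\zeta)$.
	This vanishes on $\Omega$.
	Outside $\Omega$, we have $|\widehat{\mu}(\zeta)| = \prod_j |\widehat{\mu}_j(\zeta)| \le \exp(-\gamma L/2)$.
	By Fourier inversion, $|\nu(z) - \nu'(z)| \le 2\exp(-\gamma L/2)$ for every $z$.
	Summing over the at most $2(L+1)^m$ points in the support of $\nu$ and using \eqref{eqn:L} gives $\|\nu\|_1 \le 4\sqrt{\eta} + \eps \le 2\eps$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:extract}]
	Given $\Pi$, let $\mu_j$ be the conditional law of $X_j$, and take $\mA$ from Lemma~\ref{lem:frequencies}.
	Since $\E[m - H(\mu_j)] = I(X_j;\Pi)$, item (1) follows.
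	The decoder finds any $x' \in \{0,\dots,W\}^m$ with $\mA x' = \mA x$, samples $Z$ from $\mu_1 * \cdots * \mu_L$, and outputs $Z - x'$.
	By conditional independence, $Z$ has the conditional law of $\sum_j X_j$.
	Lemma~\ref{lem:translation} with $v = x-x'$ now gives item (2).
\end{proof}

\section{From Simple Streams to Linear Sketches} \label{sec:linear}

\begin{theorem} \label{thm:linear}
	There is an absolute constant $c_1$ such that the following holds for $n \ge 2$, $k \ge 1$, $p \ge (nk)^{c_1}$, and $S \le n^2 p$.
	Suppose an $S$-bit algorithm for simple streams solves $\sP$ inside $p$-fold hosts with error $\delta$.
	Then a linear sketch solves $\sP$ inside $k$-fold hosts with error $\delta + 1/(2n)$.
	It has integer entries in $[0,(nk)^{c_1}]$ and expected dimension $O\bigl((kS/p + 1)\log(nk)\bigr)$.
\end{theorem}

\subsection{The Random Environment}

Let $U \coloneqq [n] \times [k]$, $m \coloneqq \binom{nk}{2}$, $L \coloneqq L\bigl(m,1,1/(4n)\bigr)$, and $T \coloneqq 2Lm+2$.
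Choose a prime $P \in [p/(3k), p/k]$.
We view $U \times \F_P$ as a subset of $[n] \times [p]$, preserving first coordinates, and leave the other vertices isolated.

Assign distinct elements $\bar{w} \in \F_P$ to the vertices $w \in U$.
A \emph{line} is a pair $\ell = (a,b) \in \F_P^2$, and it embeds $U$ by $\iota_\ell(w) \coloneqq (w, a + b\bar{w})$.
Every vertex of $U \times \F_P$ lies on $P$ lines.
Two lines share at most one vertex, so they share no pair of vertices.

A \emph{letter} is either $0$ or a signed pair $\pm e$ with $e \in \binom{U}{2}$, and a \emph{word} is a sequence of $T$ letters.
A word is \emph{legal} if all its prefix sums lie in $\{0,1\}^m$.
When each line plays a word, we obtain a stream of $T$ \emph{rounds}.
In round $\tau$, the lines apply their $\tau$-th letters through their embeddings, in a fixed order.
Rounds $1$ and $2$ are for preparation.
The next $Lm$ rounds form $L$ \emph{phases}, each with one round for every pair $e$.
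To \emph{insert $Y \in \{0,1\}^m$ in phase $j$} means to play $Y_e \cdot e$ in the round of that phase assigned to $e$.

We define three kinds of \emph{types}.
All letters not specified below are $0$.
\begin{itemize}
	\item \emph{Masking types.}
	For each $j \in [L]$, a line of type $j$ inserts a uniform vector in phase $j$.
	\item \emph{Erasing types.}
	For each round $\tau$ and pair $e$, there is a type $(\alpha,\beta)$ in which the word $\alpha$ has $+e$ in round $\tau$ and $\beta$ is the zero word.
	For $\tau \ge 3$, there is also a type in which both words have $+e$ in round $1$, and $\alpha$ has $-e$ in round $\tau$.
	The \emph{window} of these types is $\{\tau\}$.
	\item \emph{Exchanging types.}
	An \emph{exchange} replaces two consecutive letters $(a,b)$ by $(b,a)$ if they involve no common pair, or by $(0,0)$ if $b = -a \ne 0$.
	For each exchange and each $3 \le \tau < T$, there is a type $(\alpha,\beta)$ with window $\{\tau,\tau+1\}$.
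	In the window, $\alpha$ has $(a,b)$ and $\beta$ has its replacement.
	In rounds $1$ and $2$, both words insert the at most two edges that must be present for $(a,b)$ to be legal.
\end{itemize}
We call the last two kinds \emph{decoy types}.
A line of decoy type $(\alpha,\beta)$ plays $\alpha$ or $\beta$ according to a fair coin.
Both words are legal, they agree before the window, and they are zero after it.
For an exchanging type they also have the same sum.

There are $K = O(Tm^2)$ types in all.
Set $\eps_0 \coloneqq \sqrt{2KS}/P$.
Since $S \le 3n^2kP$, and $T$ and $K$ are polynomial in $nk$, a large enough $c_1$ ensures
\begin{align} \label{eqn:large-P}
	P \ge nk, \qquad K \ln(nkP) \le P, \qquad 4T^3 \eps_0 \le \frac{1}{4n}.
\end{align}

Each line independently draws a uniform type, a fair coin, and a uniform vector in $\{0,1\}^m$.
We also draw an independent uniform line $\ell^*$.
In the \emph{background run}, every line acts according to its type.
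In the \emph{run of a word $\omega$}, the line $\ell^*$ plays $\omega$ instead, and $M_\tau(\omega)$ denotes the state after round $\tau$.
The \emph{environment} $\Xi$ consists of $r$, $\ell^*$, and the types, coins, and vectors of the other lines.
It is independent of the type drawn by $\ell^*$.

After round $T$ comes a \emph{cleanup}.
It deletes, in a fixed order, every present edge of another line that touches a vertex of $\ell^*$.

\subsection{Rearranging the Updates on the Hidden Line}

Let $\theta = (\alpha,\beta)$ be a decoy type with window $\{\tau_1,\dots,\tau_2\}$.
Let $\Xi_{-\theta}$ be the environment without the coins of the lines of type $\theta$.
For a state $z$, start the algorithm in $z$ and run the rounds of the window, once with $\ell^*$ playing $\alpha$ and once with $\ell^*$ playing $\beta$.
Define $\Delta_\theta(z)$ as the TV distance between the two resulting states conditional on $\Xi_{-\theta}$.

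Suppose $\omega$ and $\omega'$ agree outside the window and equal $\alpha$ and $\beta$, respectively, inside it.
Given $\Xi_{-\theta}$, the state before the window is fixed, and each later state is a fixed function of the state at the end of the window.
Hence, for $\tau \ge \tau_2$,
\begin{align} \label{eqn:replace}
	\TV\bigl((\Xi_{-\theta}, M_\tau(\omega)), (\Xi_{-\theta}, M_\tau(\omega'))\bigr) \le \E \Delta_\theta\bigl(M_{\tau_1-1}(\omega)\bigr).
\end{align}
We first bound the right-hand side when $\ell^*$ has behaved like a line of type $\theta$ before the window.

\begin{lemma} \label{lem:decoy}
	For every decoy type $\theta = (\alpha,\beta)$, we have $\E \Delta_\theta\bigl(M_{\tau_1-1}(\alpha)\bigr) \le \eps_0$.
\end{lemma}

\begin{proof}
	In the background run, condition on $r$, all types and vectors, and the coins of all lines whose type is not $\theta$.
	For a line $\ell$ of type $\theta$, let $d_\ell$ be the TV distance between the laws of the state after round $\tau_2$ under the two values of its coin.
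	The remaining coins are independent, so \eqref{eqn:pinsker} and Lemma~\ref{lem:shearer} give $\sum_{\ell \text{ of type } \theta} d_\ell^2 \le 2S$.
	The line $\ell^*$ is uniform among $P^2$ lines and has type $\theta$ with probability $1/K$.
	Therefore
	\begin{align*}
		\E\bigl[d_{\ell^*}^2 \bigm| \ell^* \text{ has type } \theta\bigr] \le \frac{2KS}{P^2} = \eps_0^2.
	\end{align*}
	Under this conditioning, $\Xi$ keeps its law and $d_{\ell^*} = \Delta_\theta(M_{\tau_1-1}(\alpha))$.
	Jensen's inequality finishes the proof.
\end{proof}

The erasing types let us remove the assumption on the past.
Let $\Xi_\tau$ be the environment without the coins of the lines that have an erasing type with window in $[\tau]$.
Note that $\Xi_\tau$ still determines everything the other lines do after round $\tau$.

\begin{lemma} \label{lem:erase}
	If a word $\omega$ has no deletion in rounds $1$ and $2$, then for every $\tau$,
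	\begin{align*}
		\TV\bigl((\Xi_\tau, M_\tau(\omega)), (\Xi_\tau, M_\tau(0))\bigr) \le 3T\eps_0.
	\end{align*}
\end{lemma}

\begin{proof}
	We erase the first $\tau$ letters of $\omega$ from left to right.
	Suppose the first nonzero letter of the current word is in round $\tau' \le \tau$.
	If it is $+e$, then the word agrees through round $\tau'$ with the word $\alpha$ of an erasing type.
	By \eqref{eqn:replace} and Lemma~\ref{lem:decoy}, erasing the letter changes the law of $(\Xi_\tau,M_\tau)$ by at most $\eps_0$.

	If the letter is $-e$, then $\tau' \ge 3$, and we make three changes.
	We put $+e$ in round $1$, erase $-e$ from round $\tau'$, and erase $+e$ from round $1$.
	In each change, the two words agree with those of an erasing type through its window.
	So each change costs at most $\eps_0$.
\end{proof}

\begin{lemma}[Correctness on illegal words] \label{lem:illegal}
	Let $x \in \{0,1\}^m$ be a $k$-fold host of $G$ at $\iota$.
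	Let $\omega$ be any word, legal or not, whose letters sum to $x$ and whose first two letters are $0$.
	After the run of $\omega$ and the cleanup, the answer to the query $\iota_{\ell^*} \circ \iota$ is valid for $G$ with probability at least $1 - \delta - 1/(4n)$.
\end{lemma}

\begin{proof}
	First suppose that $\omega$ is legal.
	The lines share no pairs, so the stream is simple, and it is independent of $r$.
	Its final graph is a $p$-fold host of $G$ at $\iota_{\ell^*} \circ \iota$.
	Hence the error is at most $\delta$.

	Next, let $\omega'$ be obtained from $\omega$ by one exchange in rounds $\tau,\tau+1$ with $\tau \ge 3$, and let $\theta = (\alpha,\beta)$ be the corresponding type.
	The quantity $\Delta_\theta(z) \in [0,1]$ is a function of $z$ and $\Xi_{\tau-1}$.
	Applying Lemma~\ref{lem:erase} to both $\omega$ and $\alpha$, and then Lemma~\ref{lem:decoy}, gives
	\begin{align*}
		\E \Delta_\theta\bigl(M_{\tau-1}(\omega)\bigr) \le \E \Delta_\theta\bigl(M_{\tau-1}(\alpha)\bigr) + 6T\eps_0 \le 7T\eps_0.
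	\end{align*}
	Since $\alpha$ and $\beta$ have the same sum, $\Xi_{-\theta}$ determines the cleanup.
	The answer is therefore a function of $\Xi_{-\theta}$ and the state after round $T$.
	By \eqref{eqn:replace}, the exchange changes the error probability by at most $7T\eps_0$.

	Finally, we make $\omega$ legal.
	If it contains a letter $-e$, it also contains $+e$, because $x_e \ge 0$.
	Choose two opposite letters on $e$ with no letter on $e$ between them.
	Move one next to the other and cancel them, using at most $T$ exchanges.
	After at most $T/2$ repetitions only insertions remain, and the word is legal because $x_e \le 1$ for all $e$.
	The total change in error is at most $(T^2/2) \cdot 7T\eps_0 \le 1/(4n)$ by \eqref{eqn:large-P}.
\end{proof}

\subsection{Bounding the Information in the Transcript}

Let $X_1,\dots,X_L \in \{0,1\}^m$ be uniform and independent of each other and of $\Xi$.
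Let $\ell^*$ play $0$ in rounds $1$ and $2$ and insert $X_j$ in phase $j$.
Write $M^{(0)}$ for the state after round $2$ and $M^{(j)}$ for the state after phase $j$.
Let $Y^{(j)}$ consist of the vectors of the other lines of type $j$, and let $B_j$ consist of those of its bits whose pairs touch a vertex of $\ell^*$.
Let $\Xi^\circ$ be the environment without the vectors.
Define the transcript as
\begin{align*}
	\Pi \coloneqq \bigl(\Xi^\circ, M^{(1)}, B_1, \dots, M^{(L)}, B_L\bigr).
\end{align*}

\begin{lemma} \label{lem:information}
	Conditional on $\Pi$, the vectors $X_1,\dots,X_L$ are independent.
	Moreover, $I(X_j;\Pi) \le 6S/P + 1$ for every $j$.
\end{lemma}

\begin{proof}
	Fix $\Xi^\circ$, which determines $M^{(0)}$.
	The pairs $(X_j,Y^{(j)})$ are independent, and $(M^{(j)},B_j)$ is a function of $M^{(j-1)}$ and the $j$-th pair.
	A value of $\Pi$ thus imposes a separate constraint on each pair, so the pairs remain independent.
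	It also follows that
	\begin{align*}
		I(X_j;\Pi) = \E h_j\bigl(M^{(j-1)}\bigr),
	\end{align*}
	where $h_j(z)$ is the mutual information between $X_j$ and $(M^{(j)},B_j)$ when $\Xi^\circ$ is fixed and phase $j$ starts in state $z$.

	Let $\tau$ be the last round before phase $j$.
	Then $h_j(z) \in [0,m]$ is a function of $z$ and $\Xi_\tau$.
	Applying Lemma~\ref{lem:erase} for each value of $X_1,\dots,X_{j-1}$ gives
	\begin{align*}
		\E h_j\bigl(M^{(j-1)}\bigr) \le \E h_j\bigl(M_\tau(0)\bigr) + 3Tm\eps_0 \le \E h_j\bigl(M_\tau(0)\bigr) + 1.
	\end{align*}
	In the experiment defining $h_j(M_\tau(0))$, the line $\ell^*$ is idle until phase $j$ and then inserts a uniform vector.
	This is the background run conditioned on $\ell^*$ having type $j$.

	In the background run, condition on $r$, all types and coins, and the vectors of the lines whose type is not $j$.
	Let $Y$ be the collection of bits of the lines of type $j$, and let $M$ be the state after phase $j$.
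	For a line $\ell$ of type $j$, let $F_\ell$ index the bits of $Y$ whose pairs touch a vertex of $\ell$, including the bits of $\ell$ itself.
	Since $X_j$ and $B_j$ are independent, $I(X_j;M,B_j) \le I(X_j,B_j;M)$.
	That is, $h_j(M_\tau(0)) \le I(Y_{F_{\ell}};M)$ when $\ell^* = \ell$.

	Let $d$ be the largest number of lines of type $j$ through one vertex.
	Each bit belongs to at most $2d$ of the sets $F_\ell$, so Lemma~\ref{lem:shearer} gives $\sum_{\ell \text{ of type } j} I(Y_{F_\ell};M) \le 2dS$.
	The count at each vertex is binomial with parameters $P$ and $1/K$.
	Hence $\E d \le \ln \E \exp(d) \le \ln(nkP) + 2P/K \le 3P/K$.
	Averaging over $\ell^*$ as in Lemma~\ref{lem:decoy}, we obtain
	\begin{equation*}
		\E h_j\bigl(M_\tau(0)\bigr) \le \frac{K}{P^2} \cdot 2S \cdot \frac{3P}{K} = \frac{6S}{P}. \qedhere
	\end{equation*}
\end{proof}

\subsection{Constructing the Linear Sketch}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
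	The shared randomness is $\Pi$, whose law does not depend on the input.
	Take the matrix $\mA$ from Lemma~\ref{lem:extract}.
	By Lemma~\ref{lem:information} and $P \ge p/(3k)$, it has the stated expected dimension.

	Let $x$ be a $k$-fold host of $G$ at $\iota$, and let $D \coloneqq \sum_j X_j - x \in \{-1,\dots,L\}^m$.
	After the $L$ phases, let $\ell^*$ subtract $D$ during the last $Lm$ rounds, one unit at a time in a fixed order, padding with zeros.
	The word played by $\ell^*$ is independent of $\Xi$ and sums to $x$.
	By Lemma~\ref{lem:illegal}, the answer after the cleanup has error at most $\delta + 1/(4n)$.

	This answer is a function of $(\Pi,D,\iota)$.
	Indeed, the masking lines are idle in the last $Lm$ rounds, so these rounds can be run from $M^{(L)}$ using $\Xi^\circ$ and $D$.
	The cleanup is determined by $\Xi^\circ$ and $B_1,\dots,B_L$.
	The decoder evaluates this function with $\widehat{D}$ in place of $D$, which adds at most $1/(4n)$ to the error.
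\end{proof}

\section{From Linear Sketches to Incidence Sketches} \label{sec:local}

Throughout this section, $m \coloneqq \binom{n}{2}$ and $L \coloneqq L\bigl(n-1,W,1/(4n^2)\bigr)$, where $W = 1$ for simple graphs.

\subsection{Compressing a Noisy Sum of Vertex Contributions}

\begin{lemma} \label{lem:compress}
	Let a random variable $\Theta$ determine linear maps $\Lambda_v : \Z^{n-1} \to \Z^d$ for $v \in [n]$.
	Let $Z_{v,j} \in \Z^d$, for $v \in [n]$ and $j \in [L]$, be independent conditional on $\Theta$.
	Suppose that an independent uniform $X \in \{0,1\}^{n-1}$ satisfies
	\begin{align*}
		I(X; \Lambda_v X + Z_{v,j} \mid \Theta) \le t_v \qquad \text{for all } v,j.
	\end{align*}
	Then there is an incidence sketch whose shared randomness includes $\Theta$, with integer entries in $[0,(nW)^{O(1)}]$ and expected dimension $O\bigl((n + \sum_v t_v)\log(nW)\bigr)$, that has the following property.
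	For every $x \in \{0,\dots,W\}^m$, the pair consisting of $\Theta$ and the decoder's output is within TV distance $1/(4n)$ of
	\begin{align*}
		\Bigl(\Theta, \ \sum_v \Lambda_v x_v + \sum_{v,j} Z_{v,j}\Bigr).
	\end{align*}
\end{lemma}

\begin{proof}
	Draw independent uniform vectors $X_{v,j}$, and set $R_{v,j} \coloneqq \Lambda_v X_{v,j} + Z_{v,j}$ and $\Pi_v \coloneqq (\Theta,R_{v,1},\dots,R_{v,L})$.
	Conditional on $\Pi_v$, the vectors $X_{v,1},\dots,X_{v,L}$ are independent, and $I(X_{v,j};\Pi_v) \le t_v$.
	The shared randomness is $(\Pi_v)_v$, and vertex $v$ applies the matrix from Lemma~\ref{lem:extract} to $x_v$.
	With $D_v \coloneqq \sum_j X_{v,j} - x_v$, linearity gives
	\begin{align*}
		\sum_j R_{v,j} - \Lambda_v D_v = \Lambda_v x_v + \sum_j Z_{v,j}.
	\end{align*}
	The decoder sums the left-hand side over $v$, with $\widehat{D}_v$ in place of $D_v$.
	The $n$ experiments are independent conditional on $\Theta$, so their errors add up to at most $n/(4n^2)$.
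\end{proof}

\subsection{Splitting the Edges with a Simple Anchor}

\begin{lemma} \label{lem:local}
	There is an absolute constant $c_2$ with the following property.
	Suppose a linear sketch $\mA$ solves $\sP$ inside $k$-fold hosts with error $\delta$.
	Let $S(\mA)$ be the logarithm of the number of values that $\mA$ takes on simple graphs, and suppose that $\E S(\mA) \le \sigma k$ and $k \ge (\sigma+1) n^{c_2}$.
	Then $\sP$ has an incidence sketch with error $\delta + 1/(2n)$, integer entries in $[0,n^{c_2}]$, and expected dimension $O\bigl((\sigma+n)\log n\bigr)$.
\end{lemma}

\begin{proof}
	Write $f \coloneqq f_{\sD}$ for the uniform distribution $\sD$ on $\{0,1\}$, so $f \le S(\mA)$.
	Let $V \coloneqq [n] \times [k]$.
	Choose each $\iota(v)$ uniformly from $\{v\} \times [k]$, choose a uniform subset $C_0 \subseteq V$, and let the anchor set be $C \coloneqq C_0 \setminus \iota([n])$.

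	Set $\rho \coloneqq 1/\bigl(m + n(n-1)L\bigr)$, and color the pairs in $\binom{V}{2}$ independently.
	Each $e \in \binom{[n]}{2}$ is a color of probability $\rho$, and each $(v,j) \in [n] \times [L]$ is a color of probability $(n-1)\rho$.
	For $e = uv$, let $F_e$ be the set of pairs of color $e$ inside $C \cup \{\iota(u),\iota(v)\}$, excluding $\iota(e)$.
	Let $F_{v,j}$ be the set of pairs of color $(v,j)$ inside $C$.

	\paragraph{Hiding one edge.}
	Fix $e = uv$, and condition on $\mA$ and on $\iota$ outside $\{u,v\}$.
	Consider a uniform subset of the vertices not yet used by $\iota$, and let $F$ be the set of pairs of color $e$ inside it.
	Choose $\iota(u)$ and $\iota(v)$ independently of $F$.
	The event $\iota(e) \in F$ has probability $\rho/4$.
	Conditional on it, $(F \setminus \{\iota(e)\},\iota(e))$ has the law of $(F_e,\iota(e))$.
	As $\iota(e)$ is uniform among $k^2$ pairs, the first inequality in \eqref{eqn:averaging} gives
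	\begin{align*}
		\E\bigl[f(F_e \cup \{\iota(e)\}) - f(F_e)\bigr] \le \frac{4}{\rho} \cdot \frac{\E S(\mA)}{k^2} \le \frac{4\sigma}{\rho k}.
	\end{align*}

	Given $\mA$, $\iota$, $C$, and the coloring, draw two uniform subsets $Y_e^0,Y_e^1 \subseteq F_e$, coupled so as to maximize the probability that
	\begin{align} \label{eqn:coupling}
		\mA Y_e^0 = \mA\bigl(Y_e^1 + \iota(e)\bigr).
	\end{align}
	Do this independently for each $e$.
	By \eqref{eqn:pinsker}, \eqref{eqn:marginal}, and Jensen's inequality, some instance of \eqref{eqn:coupling} fails with probability at most $m\sqrt{8\sigma/(\rho k)}$.
	This is at most $1/(4n)$ for large $c_2$.
	Let $\Theta$ consist of the shared randomness of the given sketch and everything drawn so far.

	\paragraph{Splitting the sketch.}
	Decompose $Y_e^b = H_e^b + U_{e,u}^b + U_{e,v}^b$ into its pairs inside $C$, at $\iota(u)$, and at $\iota(v)$.
	Define
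	\begin{align} \label{eqn:Lambda}
		\Lambda_v y \coloneqq \sum_{e \ni v} y_e \, \mA\bigl(U_{e,v}^0 - U_{e,v}^1\bigr).
	\end{align}
	Let $Y_{v,j}$ be independent uniform subsets of the sets $F_{v,j}$, and let $Z_{v,j} \coloneqq \mA Y_{v,j}$.
	For a simple input graph $x$, consider the host
	\begin{align*}
		x' \coloneqq \iota(x) + \sum_e H_e^{x_e} + \sum_{v,j} Y_{v,j}.
	\end{align*}
	Each pair inside $C$ has one color, and both $Y_e^0$ and $Y_e^1$ are uniform.
	So $x'$ consists of $\iota(x)$, a uniformly random simple graph on $C$, and isolated vertices, whatever the shared randomness of the given sketch is.
	Thus $(x',\iota)$ is independent of that randomness, and the given decoder has error at most $\delta$ on $\mA x'$.

	When \eqref{eqn:coupling} holds, both values $b \in \{0,1\}$ satisfy
	\begin{align*}
		\mA\bigl(b \, \iota(e) + H_e^b\bigr) = \mA H_e^0 + b \, \mA\bigl(U_{e,u}^0 - U_{e,u}^1\bigr) + b \, \mA\bigl(U_{e,v}^0 - U_{e,v}^1\bigr).
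	\end{align*}
	Summing over $e$ shows that, except with probability $1/(4n)$,
	\begin{align} \label{eqn:split}
		\mA x' = \sum_e \mA H_e^0 + \sum_v \Lambda_v x_v + \sum_{v,j} Z_{v,j}.
	\end{align}

	\paragraph{The information at a vertex.}
	Let $F_v$ be the set of pairs from $\iota(v)$ to $C$ whose color is some $e \ni v$.
	Put $U_v(X) \coloneqq \sum_{e \ni v} U_{e,v}^{X_e}$.
	Given $\mA$, $\iota$, $C$, and the coloring, $U_v(X)$ is a uniform subset of $F_v$, and so is its complement $F_v - U_v(X)$.
	The vectors $\Lambda_v X$ and $\mA(F_v - U_v(X))$ differ by a function of $\Theta$.
	Since conditioning does not increase entropy,
	\begin{align} \label{eqn:star}
		I(X;\Lambda_v X + Z_{v,j} \mid \Theta)
		= H(\Lambda_v X + Z_{v,j} \mid \Theta) - H(Z_{v,j} \mid \Theta)
		\le \E\bigl[f(F_v \cup F_{v,j}) - f(F_{v,j})\bigr].
	\end{align}
	This also holds conditional on $(\mA,\iota,C)$.
	Under that conditioning, $F_v \cup F_{v,j}$ contains each pair inside $C \cup \{\iota(v)\}$ independently with probability $(n-1)\rho$.

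	For $w \notin B \subseteq V$, let $F$ be a random graph of this density on $B \cup \{w\}$, and define
	\begin{align*}
		g(B,w) \coloneqq \min\bigl\{n, \ \E_F[f(F) - f(F-w)]\bigr\}.
	\end{align*}
	As $H(X) < n$, we may take $t_v \coloneqq \E g(C,\iota(v))$ in Lemma~\ref{lem:compress}.

	Removing an independent uniform element of $[k]$ from a uniform subset of $[k]$ yields a set $B$ whose density with respect to the uniform law is $2(k-|B|)/k$.
	This density has mean $1$ and variance $1/k$, so the law changes by at most $1/(2\sqrt{k})$ in TV distance.
	Applying this to the $n-1$ parts other than $\{v\} \times [k]$ shows that $(C,\iota(v))$ and $(C_0 \setminus \{\iota(v)\},\iota(v))$ are within distance $n/(2\sqrt{k}) \le 1/n$.
	Moreover, $C_0 \setminus \{w\}$ is independent of the event $w \in C_0$.
	Hence
	\begin{align*}
		\sum_v t_v \le n + \frac{1}{k} \sum_{w \in V} \E g(C_0 \setminus \{w\},w)
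		= n + \frac{2}{k} \E \sum_{w \in C_0} g(C_0 \setminus \{w\},w)
		\le n + 4\sigma,
	\end{align*}
	where the last step uses the second inequality in \eqref{eqn:averaging}.

	Lemma~\ref{lem:compress} now gives an incidence sketch of the stated dimension that samples the last two sums in \eqref{eqn:split}.
	The first sum is determined by $\Theta$.
	We add it and run the given decoder with query $\iota$.
	The error is at most $\delta + 1/(4n) + 1/(4n)$.
\end{proof}

\subsection{Proving the Equivalence for Simple Graphs}

\begin{proof}[Proof of Theorem~\ref{thm:amortized}]
	For item (1), we may assume $S \le n^2p$, since otherwise we can store every entry of $x$.
	Let $k \coloneqq n^a$ for a large constant $a$, and let $c \ge \max\{c_1(a+1),c_2\}$.
	Theorem~\ref{thm:linear} gives a linear sketch $\mA$ for $k$-fold hosts with error $\delta + 1/(2n)$.
	Each of its measurements takes $(nk)^{O(1)}$ values on simple graphs.
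	So $\E S(\mA) \le \sigma k$ with
	\begin{align*}
		\sigma = O\bigl((S/p + 1)\log^2(nk)\bigr) \le O(a^2 n^4).
	\end{align*}
	For large enough $a$, we have $k \ge (\sigma+1)n^{c_2}$, and Lemma~\ref{lem:local} gives the required incidence sketch.

	For item (2), each host vertex $w \in \{v\} \times [p]$ maintains $\mA_v y$ modulo $n^{c+1}$, where $y_u$ is the number of neighbors of $w$ in $\{u\} \times [p]$ for $u \ne v$.
	This takes $O(pD\log n)$ bits.
	At the end, the vertex $w = \iota(v)$ has $y = x_v$.
	The entries of $\mA_v x_v$ lie in $[0,n^{c+1})$, so they are recovered exactly, and we can run the decoder.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
	Let $c_0$ be the constant in Theorem~\ref{thm:amortized}, taken to be an integer, and set $p \coloneqq n^{c_0}$ and $c \coloneqq c_0+1$.
	Since $\sP$ is componentwise, the algorithm on $np = n^c$ vertices solves $\sP$ inside $p$-fold hosts, with $S/p = n \cdot s(n^c)$.
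	We obtain an incidence sketch of expected dimension $O\bigl(n \, s(n^c)\log^3 n\bigr)$.
	A relabeling of $G$ is itself a host of $G$, so we may apply this sketch after a shared random permutation of the vertices.
	Then every vertex takes the same expected number of measurements.
\end{proof}

\subsection{Proving the Equivalence for Weighted Graphs}

With only $n$ anchor vertices, an edge is no longer hidden with probability $1 - 1/\mathrm{poly}(n)$.
We store the poorly hidden edges explicitly, and we hide the others better by adding up several independent copies of the noise.

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
	Let $Q = 2^\kappa$ be the least power of two with $Q \ge 12n^3$.
	Set $Q^* \coloneqq 8nm^2W\kappa Q$ and $W' \coloneqq Q^* + n^2L\kappa Q$, so $W' = (nW)^{O(1)}$.

	\paragraph{A linear sketch.}
	This step is the reduction of~\cite{JLY26}.
	On $2n$ vertices, insert $L\bigl(\binom{2n}{2},W',1/(4n)\bigr)$ independent uniform binary vectors $X_j$.
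	Then move each weight monotonically to its value in a target graph with weights at most $W'$.
	This is a strict turnstile stream of length $(nW)^{O(1)}$.
	Let $\Pi$ consist of $r$ and the states after each $X_j$.
	The $X_j$ are independent conditional on $\Pi$, and $I(X_j;\Pi) \le S$.
	The answer is a function of $\Pi$ and the difference between $\sum_j X_j$ and the target.
	So Lemma~\ref{lem:extract} gives a linear sketch $\mA$ with error $\delta + 1/(4n)$ on $2n$-vertex graphs with weights at most $W'$.
	The logarithm of the number of its values on these graphs has expectation at most $\sigma = O\bigl((S+1)\log^2(nW)\bigr)$.

	\paragraph{Good edges.}
	Let $\iota : [n] \to [2n]$ be a uniform injection, and let $C$ be the complement of its image.
	For $e = uv$, let $F_e$ contain all pairs inside $C \cup \{\iota(u),\iota(v)\}$ except $\iota(e)$.
	Let $\sD$ be uniform on $\{0,\dots,Q-1\}$.
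	Call $e$ \emph{good} if $f_{\sD}(F_e \cup \{\iota(e)\}) - f_{\sD}(F_e) \le 1/8$, and \emph{bad} otherwise.
	Given the set $C \cup \{\iota(u),\iota(v)\}$, the pair $\iota(e)$ is uniform in it.
	By \eqref{eqn:averaging} and Markov's inequality, the expected number of bad edges is at most $8\sigma m/\binom{n+2}{2} \le 8\sigma$.
	We spend one measurement on the weight of each bad edge.

	Let $e$ be good, let $a \coloneqq \mA\iota(e)$, and let $\mu$ be the law of $\mA Y$ when $Y$ has independent $\sD$-distributed entries on $F_e$.
	For an independent $B \sim \sD$, \eqref{eqn:marginal} gives $I(B;Ba + \mA Y) \le 1/8$.
	By Pinsker's inequality, there is a value $b$ such that the law $\nu$ of $(B-b)a + \mA Y$ satisfies $\|\mu - \nu\|_1 \le 1/2$.
	Also, $\|\nu - \delta_a * \nu\|_1 \le 2/Q$.
	Writing $\xi \coloneqq \mu - \nu$, we have the telescoping identity
	\begin{align*}
		\mu^{*\kappa} = \xi^{*\kappa} + \nu * \sum_{i=0}^{\kappa-1} \xi^{*i} * \mu^{*(\kappa-1-i)}.
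	\end{align*}
	It follows that $\|\mu^{*\kappa} - \delta_a * \mu^{*\kappa}\|_1 \le 2 \cdot 2^{-\kappa} + 2 \cdot 2/Q = 6/Q$.

	Hence we can draw $Y_e^0$ and $Y_e^1$, each with independent $\sD^{*\kappa}$-distributed entries on $F_e$, so that \eqref{eqn:coupling} fails with probability at most $3/Q$.
	For bad $e$, draw $Y_e^0$ from the same law and set $Y_e^1 \coloneqq Y_e^0$.
	These draws are independent across $e$.
	Except with probability $3m/Q \le 1/(8n)$, all good edges satisfy \eqref{eqn:coupling}.
	Define $\Theta$, $H_e^b$, $U_{e,v}^b$, and the maps $\Lambda_v$ in \eqref{eqn:Lambda} as before.

	\paragraph{Splitting the sketch.}
	Let $\sD' \coloneqq \sD^{*(n-1)\kappa}$.
	Let each $Y_{v,j}$ have independent $\sD'$-distributed entries on $\binom{C}{2}$, and let $Z_{v,j} \coloneqq \mA Y_{v,j}$.
	Let $H^*$ have independent uniform entries from $\{0,\dots,Q^*-1\}$ on $\binom{C}{2}$.
	For an input $x$, the host $x' \coloneqq \iota(x) + H^* + \sum_{v,j} Y_{v,j}$ has weights at most $W'$, and $(x',\iota)$ is independent of $\Pi$.
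	When all good edges satisfy \eqref{eqn:coupling},
	\begin{align} \label{eqn:weighted-split}
		\mA x' = \sum_{e \text{ bad}} x_e \, \mA\iota(e) + \sum_v \Lambda_v x_v + \sum_{v,j} Z_{v,j} + \mA(H^* + R),
	\end{align}
	where $R \coloneqq \sum_e x_e (H_e^0 - H_e^1)$.
	The residual $R$ has $m$ entries, each of absolute value at most $mW\kappa Q$, and it is independent of $H^*$ given $C$.
	Dropping it therefore changes the joint law of $\Theta$ and the right-hand side by at most $m^2W\kappa Q/Q^* = 1/(8n)$.

	\paragraph{The information at a vertex.}
	Given $\mA$ and $\iota$, the vector $U_v(X) = \sum_{e \ni v} U_{e,v}^{X_e}$ has independent $\sD'$-distributed entries on the pairs from $\iota(v)$ to $C$.
	Since $\sD'$ is symmetric about its mean, the law of $-U_v(X)$ is a translate of the law of $U_v(X)$.
	As in \eqref{eqn:star}, with $F \coloneqq \binom{C \cup \{\iota(v)\}}{2}$,
	\begin{align*}
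		I(X;\Lambda_v X + Z_{v,j} \mid \Theta) \le \E\bigl[f_{\sD'}(F) - f_{\sD'}(F - \iota(v))\bigr] \le \frac{2\sigma}{n+1}.
	\end{align*}
	The last step uses \eqref{eqn:averaging} and the fact that $\iota(v)$ is uniform in $C \cup \{\iota(v)\}$ given this set.

	By Lemma~\ref{lem:compress}, an incidence sketch of expected dimension $O\bigl((n+\sigma)\log(nW)\bigr)$ samples the two middle sums in \eqref{eqn:weighted-split}.
	The decoder adds the contribution of the bad edges and a fresh sample of $\mA H^*$.
	It then runs the decoder of $\mA$ and converts the answer for the host into an answer for $x$.
	The error is at most $\delta + \frac{1}{4n} + \frac{1}{8n} + \frac{1}{8n} + \frac{1}{4n} < \delta + \frac{1}{n}$, and the expected dimension is $O\bigl((S+n)\log^3(nW)\bigr)$.
\end{proof}

\section{AI Methodology}

The results and the text of this paper were produced by an AI model, Claude, starting from~\cite{CCY26}.
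The proofs have not been checked by a human reader.

\end{document}
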